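\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbk{\Bbbk}
\def\bbc{\mathbb{C}}
\def\bbf{\mathbb{F}}
\def\bbq{\mathbb{Q}}
\def\bbz{\mathbb{Z}}
\def\ggg{\mathfrak{g}}
\def\gl{\mathfrak{gl}}
\def\mmm{\mathfrak{m}}
\def\ppp{\mathfrak{p}}
\def\uuu{\mathfrak{u}}
\def\levi{\mathfrak{l}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cZ{\mathcal{Z}}
\def\sfP{\mathsf{P}}
\def\sfC{\mathsf{C}}
\def\bE{\mathbf{E}}
\def\bS{\mathbf{S}}
\def\bJ{\mathbf{J}}
\def\bw{\mathbf{w}}
\def\bo{\mathbf{o}}
\def\bi{\mathbf{i}}
\def\bj{\mathbf{j}}
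\def\br{\mathbf{r}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Irreducible modular representations of $\gl(m|n)$]{Canonical bases and the irreducible representations of general linear Lie superalgebras with arbitrary $p$-characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{Mathematics Subject Classification} (2020). Primary 17B50. Secondary 17B10, 17B37, 20C08.}

\begin{abstract}
We determine the dimension and the character of every irreducible representation of the Lie superalgebra $\gl(m|n)$ in characteristic $p>2$, with arbitrary $p$-character. When $p$ is large compared with $m+n$, the answer is given by multiplicities of simple perverse sheaves attached to a framed cyclic quiver, and these are coefficients of Lusztig's canonical basis. This is an analogue for $\gl(m|n)$ of Lusztig's conjecture on non-restricted representations. For every odd prime the same formula holds with the $p$-canonical basis. The proof uses a Schur--Weyl duality built on a module of Kac--Weisfeiler dimension, and a bound for the bad primes of quiver Hecke algebras which does not depend on the length of the cycle.
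\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{} Each irreducible module over a restricted Lie algebra $\ggg$ has a $p$-character $\chi$, and a basic problem is to find the dimensions of the irreducible modules over the reduced enveloping algebra $U_\chi(\ggg)$. For reductive $\ggg$, Premet \cite{Pr} proved the lower bound predicted by Kac and Weisfeiler. Lusztig \cite{Lu2} conjectured that all irreducible modules are described by a canonical basis. This was proved for large $p$ by Bezrukavnikov and Mirkovi\'c \cite{BM}, and Bezrukavnikov and Losev \cite{BL} derived Kazhdan--Lusztig type dimension formulas.

\subsection{} Much less is known for Lie superalgebras. Wang and Zhao \cite{WZ} established the super Kac--Weisfeiler bound for basic Lie superalgebras. Zeng and Shu \cite{ZS1} reduced its sharpness for large $p$ to the existence of small representations of finite $W$-superalgebras, and they proved sharpness for $\gl(m|n)$ in \cite{ZS2}. These results concern the smallest dimension only.

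Over $\bbc$, the irreducible characters of $\gl(m|n)$ are given by Kazhdan--Lusztig theory \cite{Se,Br,CLW}, and Cheng and Wang \cite{CW} recently did the same for finite $W$-superalgebras of type $A$. We know of no earlier formula for the irreducible $U_\chi(\gl(m|n))$-modules with general $m$, $n$ and $\chi$. The purpose of this paper is to prove one.

\subsection{}\label{0.3} Let $\ggg=\gl(V)=\gl(m|n)$ and $N=m+n$. By \cite[Theorem 5.2]{WZ}, every irreducible module is parabolically induced from the centralizer of the semisimple part of its $p$-character. This centralizer is a direct sum of general linear Lie superalgebras, and a twist by a one-dimensional module makes the $p$-character nilpotent. It therefore suffices to treat $\chi=\str(e\,\cdot)$, where $e\in\ggg_{\bar0}$ is nilpotent. Put
$$d_i=\dim\ggg_{\bar i}-\dim\ggg^e_{\bar i},\qquad \delta=p^{d_0/2}2^{d_1/2}.$$
Thus $\delta$ is the super Kac--Weisfeiler bound.

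Let the Jordan blocks of $e$, which we call \emph{rows}, have lengths $\ell_1\leqslant\dots\leqslant\ell_a=l$. Put $\epsilon_r=1$ if row $r$ is even and $\epsilon_r=-1$ if it is odd. A \emph{tableau} is a tuple $A=(A_1,\dots,A_a)$, where $A_r$ is a multiset of $\ell_r$ elements of $\bbf_p$. Highest weight theory labels the irreducible $U_\chi(\ggg)$-modules $L(A)$ by tableaux. Each of them is graded by $\bbz^a$, uniquely up to shift, and so has a character $\ch L(A)\in\bbz[t_1^{\pm1},\dots,t_a^{\pm1}]$; see \S\ref{1.1}. There is an explicit module $M=L(A^0)$ of dimension $\delta$, whose character is the product \eqref{chM}. Viewing multisets as elements of $\bbz[\bbf_p]$, its tableau is
\begin{equation}\label{A0}
A^0_r=\sum_{j=1}^{\ell_r}\Big[-\sum_{s<r,\ \ell_s\geqslant j}\epsilon_s\Big].
\end{equation}

We add two auxiliary rows $r=-1,0$ of length zero, one even and one odd. Let $\gamma=(\gamma_r)_{-1\leqslant r\leqslant a}$ be a tuple of dimension vectors $\gamma_r\in\bbz_{\geqslant0}^{\bbf_p}$, with sum $\nu$. Call $\gamma$ \emph{proper} if $\gamma_{-1}=\gamma_0=0$. Put $\lambda(\gamma)=(|\gamma_r|)_r$, and order such tuples lexicographically, starting from $r=-1$. For proper $\gamma$ define $A(\gamma)$ by
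$$A(\gamma)_r=A^0_r+\sum_{i\in\bbf_p}\gamma_r(i)\big([i+\epsilon_r]-[i]\big).$$

Let $U=\bigoplus_{i\in\bbf_p}U_i$ be a complex vector space of dimension $\nu$. The group $G_\nu=\prod_i GL(U_i)$ acts on
$$\bE_\nu=\bigoplus_{i\in\bbf_p}\Hom(U_{i+1},U_i)\oplus U_0^{\oplus l}.$$
Consider the variety of points $(y,w_1,\dots,w_l)\in\bE_\nu$ together with a graded flag $0=U^{-2}\subset U^{-1}\subset\dots\subset U^a=U$ such that $\dim U^r/U^{r-1}=\gamma_r$ and
\begin{equation}\label{flag}
yU^r\subset U^r\ \ (\epsilon_r=1),\qquad yU^r\subset U^{r-1}\ \ (\epsilon_r=-1),\qquad w_j\in\sum_{\ell_r<j}U^r .
\end{equation}
It is smooth, and proper over $\bE_\nu$. For a field $F$, let $\cL^F_\gamma$ be the direct image of its constant sheaf with coefficients in $F$, in the $G_\nu$-equivariant derived category of $\bE_\nu$. We consider summands up to shift, and write $[\cL:\cE]$ for the multiplicity of $\cE$ in $\cL$, summed over all shifts.

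A proper $\gamma$ is \emph{$F$-admissible} if $\cL_\gamma^F$ has an indecomposable summand $\cE^F_\gamma$ which is not a summand of any $\cL^F_{\gamma'}$ with $\lambda(\gamma')>\lambda(\gamma)$. Let $\Gamma^F(A)$ be the finite set of $F$-admissible $\gamma$ with $A(\gamma)=A$ and $|\nu|\leqslant3pN^3$. For $F=\bbq$ the summands are simple perverse sheaves, by the decomposition theorem.

\subsection{} Our main result is the following theorem.

\begin{theorem}\label{main}
For each $N$ there is a number $p_0(N)$ with the following property. Let $m+n=N$ and $p\geqslant p_0(N)$, let $\chi$ be a nilpotent $p$-character of $\gl(m|n)$, and let $A$ be a tableau. Then $\Gamma^\bbq(A)$ is nonempty, the simple perverse sheaf $\cE^\bbq_\gamma$ is unique for each $\gamma\in\Gamma^\bbq(A)$, and
$$\dim L(A)=\delta\cdot\min_{\gamma\in\Gamma^\bbq(A)}\ \sum_{\gamma'}[\cL^\bbq_{\gamma'}:\cE^\bbq_\gamma].$$
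If $\gamma$ attains the minimum, then up to a shift of grading
$$\ch L(A)=\ch M\cdot\sum_{\gamma'}[\cL^\bbq_{\gamma'}:\cE^\bbq_\gamma]\,t^{\lambda(\gamma')}.$$
\end{theorem}

Each multiplicity in this formula is the coefficient of an element of Lusztig's canonical basis in an explicit monomial, for a cycle of length $p+2$ with $l$ pendant vertices (Proposition \ref{thin}). The minimum only serves to remove Frobenius twists. If no two rows have the same length and parity, every $\gamma\in\Gamma^\bbq(A)$ attains it.

For the remaining odd primes it is enough to change the coefficients of the sheaves to the ground field $\bbk$. The canonical basis is then replaced by the $p$-canonical basis.

\begin{theorem}\label{allp}
For every odd prime $p$, the conclusions of Theorem \ref{main} hold with $\cL^\bbk_\gamma$, $\cE^\bbk_\gamma$ and $\Gamma^\bbk(A)$ in place of $\cL^\bbq_\gamma$, $\cE^\bbq_\gamma$ and $\Gamma^\bbq(A)$.
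\end{theorem}

\subsection{} Theorem \ref{main} does not follow from Theorem \ref{allp} by the usual argument of reduction modulo large primes, because the quiver and the dimension vector grow with $p$. The main difficulty is to bound the bad primes uniformly, and we do this in the following form. Write $R^\Lambda_\nu$ for a cyclotomic quiver Hecke (KLR) algebra.

\begin{theorem}\label{uniform}
For each $K$ there is a number $p_1(K)$ with the following property. Let $Q$ be a quiver whose underlying graph is a cycle of any length $\geqslant3$ with at most $K$ pendant vertices. Suppose that $\sum_i\Lambda_i\leqslant K$ and that $\nu_i\leqslant K$ for all $i$. Then every simple $R^\Lambda_\nu$-module over $\bbq$ remains absolutely simple modulo every prime $p\geqslant p_1(K)$.
\end{theorem}

Several ingredients come from earlier work. The tensor space of \S\ref{2.1} and its embedding into a rectangular one are those of Brundan and Kleshchev \cite{BK1}, adapted to superspaces in characteristic $p$. For its endomorphism algebras in the even case see also \cite{SoW}, and for modular $W$-algebras of type $A$ see \cite{GT}. The description of convolution algebras by divisibility conditions follows \cite{GKV}. The passage from Hecke and Schur algebras to quivers goes back to \cite{BK2,Ro,StW,MiS,MkS}. Varieties which mix the first two conditions in \eqref{flag} are related to those used in \cite{Ya} to construct $U(\gl(m|n))$ over $\bbc$. Subdividing an edge is an idea of Maksimau \cite{Mk2}, and is related to the runner removal theorems of \cite{JM,Fa}. In our situation a long arc of the cycle is traversed in both directions, so these results do not shorten it, and Theorem \ref{uniform} needs a different argument.

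\subsection{} Section \ref{s1} collects facts on highest weights and on the module $M$. Section \ref{s2} proves a Schur--Weyl duality on $M\otimes V^{\otimes d}$, and reads off the modules $L(A)$ from a Schur superalgebra $S$. Section \ref{s3} identifies $S$ with a quotient of a convolution algebra, and relates it to KLR algebras. Section \ref{s4} proves Theorem \ref{uniform}; it is independent of the preceding sections. The proofs of Theorems \ref{main} and \ref{allp} are completed in Section \ref{s5}.

\subsection{} Throughout, $\bbk$ is algebraically closed of characteristic $p>2$. Tensor products of superspaces obey the sign rule, and $\Hom$ means all linear maps commuting with the given operators. We do not distinguish a supermodule from its parity shift. Homology means equivariant Borel--Moore homology.

\section{Highest weights and a module of minimal dimension}\label{s1}

In this section we fix notation and describe the module $M$.

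\subsection{Highest weights}\label{1.1}
Choose a homogeneous basis $v_\alpha$ of $V$, indexed by the boxes $\alpha=(r,j)$ with $1\leqslant j\leqslant\ell_r$, such that $ev_{r,j}=v_{r,j-1}$ and $v_{r,0}=0$. Put $\row\alpha=r$, $\col\alpha=j$ and $\epsilon_\alpha=\epsilon_r$. Order the boxes lexicographically, and let $e_{\alpha\beta}$ be the matrix units. Let $V_r$ be the span of row $r$, and put
$$\cB=\ggg^e=\End_{\bbk[e]}(V),\qquad G_e=\cB_{\bar0}^\times.$$
The group $G_e$ is connected. The operators which are scalar on each $V_r$ form a maximal torus $T$ of $G_e$, and we order its character group $\bbz^a$ lexicographically. We have $\ggg=\uuu^-\oplus\levi\oplus\uuu$, where $\levi=\bigoplus_r\gl(V_r)$ and $\uuu$ is spanned by the $e_{\alpha\beta}$ with $\row\alpha<\row\beta$.

The function $\chi$ vanishes on the upper triangular matrices and on $\uuu^-$. To a highest weight $\mu$, with coordinates $\mu_\alpha\in\bbf_p$, attach the residues
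$$a_\alpha=\epsilon_\alpha\mu_\alpha-\sum_{\beta<\alpha}\epsilon_\beta$$
and the tableau whose $r$-th entry is $\{a_{r,1},\dots,a_{r,\ell_r}\}$. The Lie algebra $\levi$ is purely even, and $\chi|_\levi$ is regular nilpotent. Hence the simple $U_\chi(\levi)$-modules are the baby Verma modules. They have dimension $\kappa=\prod_rp^{\ell_r(\ell_r-1)/2}$ and are classified by tableaux \cite[\S10]{Ja}.

By the triangular decomposition, each simple $U_\chi(\ggg)$-module admits a $T$-grading, and its component of largest weight is a simple $U_\chi(\levi)$-module. This gives a bijection between the simple modules of the two algebras, and defines $L(A)$. Since $T$ contains the parity operator, simple modules and simple supermodules are the same here.

\subsection{Central characters}\label{1.2}
Put $\Omega=\sum_{\alpha,\beta}\epsilon_\beta\,e_{\alpha\beta}\otimes e_{\beta\alpha}$; on $V\otimes V$ this is the super flip. The coefficients of $1+\str_V(u-\Omega)^{-1}$ are central in $U(\ggg)$, and this series acts on a highest weight vector by $\prod_\alpha(u-a_\alpha+\epsilon_\alpha)/(u-a_\alpha)$. So the central character determines
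$$\wt=\sum_{\epsilon_\alpha=1}[a_\alpha]-\sum_{\epsilon_\alpha=-1}[a_\alpha+1]\in\bbz[\bbf_p]$$
(cf.\ \cite{Ku}). The tensor product of a baby Verma module with $V$ is filtered by baby Verma modules. On the factor in which $\mu_\alpha$ is increased by one, $\Omega$ acts by $a_\alpha$. We obtain the following rule.
\begin{itemize}
\item[(C)] Suppose that all composition factors of a $U_\chi(\ggg)$-module $Y$ have $\wt=w$. Then the eigenvalues of $\Omega$ on $Y\otimes V$ lie in $\bbf_p$, and all composition factors of the generalized $i$-eigenspace have $\wt=w+[i+1]-[i]$.
\end{itemize}
This also applies to $\ggg_r=\gl(V_1\oplus\dots\oplus V_r)$. We write $\wt_r(A)$ for the above sum taken over the first $r$ rows of $A$.

\subsection{The module $M$}\label{1.3}
Grade $\ggg$ by $\deg e_{\alpha\beta}=\col\beta-\col\alpha$, and put $\ppp=\ggg(\geqslant0)$ and $\mmm=\ggg(<0)$. Then $\cB\subset\ppp$. The spaces $\cB$ and $\ggg(0)$ have the same superdimension, as both are counted by the numbers $\min(\ell_r,\ell_s)$. Therefore $\dim U_\chi(\mmm)=\delta$. Let $c$ be the character of $\ppp$ with $c(e_{\alpha\alpha})=\epsilon_\alpha\sum_{\col\beta<\col\alpha}\epsilon_\beta$, and set
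$$M=U_\chi(\ggg)\otimes_{U_\chi(\ppp)}\bbk_c .$$
The group $G_e$ acts on $M$ by $g(u\otimes1)=\Ad_g(u)\otimes1$. Writing $t_\alpha=t_{\row\alpha}$, we have
\begin{equation}\label{chM}
\ch M=\prod_{\substack{\col\alpha>\col\beta\\ \epsilon_\alpha=\epsilon_\beta}}\ \sum_{k=0}^{p-1}(t_\alpha/t_\beta)^k\ \cdot\prod_{\substack{\col\alpha>\col\beta\\ \epsilon_\alpha\neq\epsilon_\beta}}(1+t_\alpha/t_\beta).
\end{equation}
Let $m_+\in M$ be the PBW monomial in which each root vector of $\mmm\cap\uuu$ has maximal exponent and no other root vector occurs.

\begin{lemma}\label{mplus}
The $T$-weight of $m_+$ is the largest weight of $M$, and its weight space has dimension $\kappa$. The vector $m_+$ is a highest weight vector with tableau $A^0$.
\end{lemma}

\begin{proof}
The monomials of largest weight are the products of $m_+$ with monomials in $\mmm\cap\levi$. This proves the first assertion, and shows that $\uuu m_+=0$. Straightening preserves the degree of a monomial, except that the relation $y^p=\chi(y)^p$ raises it. As $m_+$ has the largest degree in its weight space, it is killed by $\levi\cap\ggg(>0)$.

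A root vector $e_{\alpha\beta}$ of $\mmm\cap\uuu$ has exponent $-\epsilon_\alpha\epsilon_\beta$ modulo $p$ in $m_+$. Hence the weight $\mu$ of $m_+$ satisfies
$$\epsilon_\alpha\mu_\alpha=\sum_{\col\beta<\col\alpha}\epsilon_\beta-\sum_{\substack{\row\beta>\row\alpha\\ \col\beta<\col\alpha}}\epsilon_\beta+\sum_{\substack{\row\beta<\row\alpha\\ \col\beta>\col\alpha}}\epsilon_\beta .$$
Subtracting $\sum_{\beta<\alpha}\epsilon_\beta$ gives \eqref{A0}.
\end{proof}

\subsection{Divided powers}
For a superalgebra $\cA$ put $\Gamma^d\cA=(\cA^{\otimes d})^{\mathfrak S_d}$. A homogeneous basis of $\cA$ gives a basis of $\Gamma^d\cA$, consisting of the orbit sums of those pure tensors in which no odd factor is repeated. Write $z^{(k)}$ for $z$ acting on the $k$-th tensor factor. The following lemma is standard (cf.\ \cite{EK}).

\begin{lemma}\label{gen}
The algebra $\Gamma^d\cB$ is generated by the elements $g^{\otimes d}$ with $g\in G_e$ and $\sum_kz^{(k)}$ with $z\in\cB_{\bar1}$.
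\end{lemma}

\begin{proof}
By Zariski density, the elements $g^{\otimes j}$ span $\Gamma^j\cB_{\bar0}$. The product of $g^{\otimes d}$ with the elements attached to $z_1,\dots,z_i$ is the shuffle product of $z_1g,\dots,z_ig$ and $g^{\otimes(d-i)}$, modulo tensors with fewer odd factors. Now use induction on $i$.
\end{proof}

\section{Schur--Weyl duality with a $p$-character}\label{s2}

In this section we show that the irreducible $U_\chi(\ggg)$-modules can be recovered from the endomorphism algebra of a tensor space.

\subsection{The tensor space}\label{2.1}
Let $H=H_d$ be the degenerate affine Hecke algebra, with generators $s_k$ and $x_k$ satisfying $x_{k+1}=s_kx_ks_k+s_k$. It acts on $M_d=M\otimes V^{\otimes d}$, with $s_k$ acting by super flips and $x_k=\sum_{0\leqslant i<k}\Omega_{ik}$. This action commutes with $\ggg$ and $G_e$.

Let $X$ be the quotient of $M_d$ by the images of all $y-\chi(y)$ with $y\in\mmm$, and let $\pr:M_d\to X$ be the projection. The map $v\mapsto\pr(1\otimes v)$ identifies $V^{\otimes d}$ with $X$. For $y\in\mmm$ we have $\pr(y1\otimes v)=\chi(y)v-yv$. Let $v$ be a basis tensor whose $i$-th entry lies in column $j_i$. Applying the last identity to $\Omega_{0k}$, we find
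\begin{equation}\label{xk}
x_kv=e^{(k)}v+\sum_{i<k,\ j_i\geqslant j_k}(i\,k)v-\sum_{i>k,\ j_i<j_k}(i\,k)v ;
\end{equation}
the diagonal terms cancel by the choice of $c$. This formula has integer coefficients and satisfies the relations of $H$ for every odd $p$. So it defines an $H$-module $X$ over any field. Put
$$S=\End_H(X).$$

Filter $X$ by $\deg v_{r,j}=\ell_r-j$. On $\gr X=V^{\otimes d}$ the element $x_k$ acts as $e^{(k)}$. Hence
\begin{equation}\label{grS}
\gr S\subset\Gamma^d\cB .
\end{equation}
The $T$-weight spaces $X_\lambda$ are $H$-submodules. For a weight $\lambda$ put
$$n_r=\lambda_1+\dots+\lambda_r,\qquad v_\lambda=v_{1,\ell_1}^{\otimes\lambda_1}\otimes\dots\otimes v_{a,\ell_a}^{\otimes\lambda_a}.$$

\begin{lemma}\label{pres}
The $H$-module $X_\lambda$ is generated by $v_\lambda$, with defining relations
$$s_kv_\lambda=\epsilon_rv_\lambda\quad(n_{r-1}<k<n_r),\qquad x_1^{\ell_r}H_{n_r}v_\lambda=0\quad(n_r>0).$$
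\end{lemma}

\begin{proof}
The vector $v_\lambda$ generates $\gr X_\lambda$. By \eqref{xk}, $x_1$ strictly lowers the column of the first entry, and the first $n_r$ entries of the tensors in $H_{n_r}v_\lambda$ lie in columns $\leqslant\ell_r$. So the relations hold. Conversely, let $n_{r-1}<k\leqslant n_r$. In the associated graded of the module presented by the relations, $x_1^{\ell_r}(1\,k)v_\lambda=0$ gives $x_k^{\ell_r}v_\lambda=0$. That module therefore has dimension at most $\dim X_\lambda$.
\end{proof}

Let $f$ be a polynomial in the $x_k$ which is symmetric in each block $n_{r-1}<k\leqslant n_r$. Then $fv_\lambda$ satisfies the relations of the lemma, so $v_\lambda\mapsto fv_\lambda$ defines an element of $S$. By (C), the eigenvalues of the $x_k$ lie in $\bbf_p$. Thus every $S$-module $Y$ has decompositions
$$Y=\bigoplus_\lambda Y_\lambda=\bigoplus_{\gamma\text{ proper}}Y_\gamma .$$
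Here $Y_\lambda$ is the image of the projection onto $X_\lambda$, and $Y_\gamma\subset Y_{\lambda(\gamma)}$ is the generalized eigenspace on which the variables of the $r$-th block have $\gamma_r$ as their multiset of eigenvalues. Put $\ch Y=\sum_\lambda\dim Y_\lambda\,t^\lambda$.

\subsection{The double centralizer property}
Let $\widehat S\subset\End(M_d)$ be the algebra generated by $U_\chi(\ggg)$ and $G_e$.

\begin{prop}\label{dc}
The module $M$ is simple, and the following hold.
\begin{itemize}
\item[(1)] $\widehat S=\End_H(M_d)$.
\item[(2)] $M_d\cong M\otimes X$ as modules for $T$ and $H$, where $H$ acts on the second factor.
\item[(3)] $\dim\widehat S(m_+\otimes v_\lambda)\geqslant\dim\Hom_H(X_\lambda,M_d)$.
\end{itemize}
\end{prop}

\begin{proof}
Replacing $e$ by $s^{-2}e$, with $s\in\bbk^\times$, amounts to rescaling the basis of $V$. So it suffices to prove the assertions for one value of $s$. We let $s$ tend to zero.

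For $y\in\ggg$ put $\hat y=sy-s^{-1}\chi(y)$. Then
$$[\hat y,\hat y']=\chi([y,y'])+s\,\widehat{[y,y']}.$$
Also $\hat y^p=0$ for each even root vector $y\in\mmm$, and $\hat y1=sc(y)1$ for $y\in\ppp$. Take as a basis of $M$ the PBW monomials in the $\hat y$, for root vectors $y\in\mmm$. In this basis all $\hat y$ act by matrices over $\bbk[s]$. So do $g\in G_e$ and $z\in\cB$, because $\Ad_g\hat y=\widehat{\Ad_gy}$ and $[z,\hat y]=\widehat{[z,y]}$.

At $s=0$, the space $M$ becomes the truncated symmetric superalgebra of $\mmm$. The element $\hat y$ acts by multiplication if $y\in\mmm$, and by the derivation $\chi([y,\cdot])$ if $y\in\ppp$. Every partial derivative arises in this way, because $\mathrm{ad}\,e$ is injective on $\mmm$. Hence the $\hat y$ generate $\End(M)$ at $s=0$, and so for general $s$. Thus $M$ is simple.

(1) At $s=0$ the operators $\hat y$, $z$, $g$ act on $M_d$ as $\hat y\otimes1$, $z\otimes1+\sum_k1\otimes z^{(k)}$ and $g\otimes g^{\otimes d}$. By Lemma \ref{gen}, they generate an algebra containing $\End(M)\otimes\Gamma^d\cB$. On the other hand, $s^2x_k$ is polynomial in $s$ and specializes to $1\otimes e^{(k)}$. The commutant of these specializations and of $\mathfrak S_d$ is exactly $\End(M)\otimes\Gamma^d\cB$. By semicontinuity of ranks, for general $s$ we have
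$$\dim\widehat S\geqslant\delta^2\dim\Gamma^d\cB\geqslant\dim\End_H(M_d).$$
Since $\widehat S\subset\End_H(M_d)$, this proves (1).

(2) The map $\pr$ is polynomial in $s$, and at $s=0$ it takes the constant term in $M$. For each basis vector $b$ of $M$, choose a $T$-homogeneous noncommutative polynomial $u_b$ in the $\hat y$ which, at $s=0$, sends $b$ to $1$ and kills the other basis vectors. The map $\xi\mapsto\sum_bb\otimes\pr(u_b\xi)$ commutes with $T$ and $H$, and is the identity at $s=0$. So it is an isomorphism for general $s$.

(3) Up to a scalar, $m_+$ is one of our basis vectors. At $s=0$ the vector $m_+\otimes v_\lambda$ generates $M\otimes(\Gamma^d\cB)v_\lambda$. As in \eqref{grS}, we have $\dim(\Gamma^d\cB)v_\lambda\geqslant\dim\Hom_H(X_\lambda,X)$. Now use (2) and semicontinuity.
\end{proof}

\subsection{Simple modules}
By Proposition \ref{dc}, the functor $Y\mapsto\widehat Y=\Hom_H(X,M_d)\otimes_SY$ is an equivalence from $S$-modules to $\widehat S$-modules, and $\ch\widehat Y=\ch M\cdot\ch Y$.

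\begin{prop}\label{simple}
Let $Y$ be a simple $S$-module, and let $\lambda$ be its largest weight.
\begin{itemize}
\item[(1)] We have $\dim Y_\lambda=1$, so that $Y_\lambda=Y_\gamma$ for a unique $\gamma$. This $\gamma$ determines $Y$, and $A(\gamma)$ is a tableau.
\item[(2)] There is a $T$-graded space $Z$ with $\ch M\cdot\ch Y=\ch L(A(\gamma))\cdot\ch Z$. If no two rows have the same length and parity, then $\dim Z=1$.
\item[(3)] Every tableau is of the form $A(\gamma)$ for some $d\leqslant3pN^3$ and some simple $Y$ with $\dim Z=1$.
\end{itemize}
\end{prop}

\begin{proof} We proceed in four steps.

\emph{Step 1.} The connected group $G_e$ normalizes the image of $U_\chi(\ggg)$ in $\widehat S$. Hence $\widehat Y$ is semisimple and isotypic over $U_\chi(\ggg)$. Write $\widehat Y=L\otimes Z$, where $L=L(A)$ and $Z=\Hom_\ggg(L,\widehat Y)$. The pairs $(g,\phi)\in G_e\times GL(L)$ in which $\phi$ implements $\Ad_g$ form a central extension $\widetilde G$ of $G_e$ by $\bbk^\times$. A grading of $L$ splits it over $T$.

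By the definition of $\widehat S$, the space $Z$ is a simple rational $\widetilde G$-module. So $Z$ is determined by its largest weight, which has multiplicity one. It follows that $Y$ is determined by $A$ and $\lambda$, and that the top weight space of $\widehat Y$ has dimension $\kappa$. By Lemma \ref{mplus}, $\dim Y_\lambda=1$. If no two rows have the same length and parity, then $\widetilde G$ is solvable and $\dim Z=1$. To prove (1) and (2), it remains to show that $A=A(\gamma)$.

\emph{Step 2.} Evaluation at $v_\lambda$ identifies $\Hom_H(X_\lambda,M_d)$ with an $\widehat S$-submodule $P_\lambda$ of $M_d$. We claim that $\xi=m_+\otimes v_\lambda$ lies in $P_\lambda$ and generates it.

Let $h_r$ be the cocharacter of $T$ which scales the first $r$ rows, and let $M^{(r)}$ be the top weight space of $M$ for $h_r$. It contains $m_+$. The top weight space of $M_{n_r}$ is
$$K_r=M^{(r)}\otimes(V_1\oplus\dots\oplus V_r)^{\otimes n_r}.$$
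By Proposition \ref{dc}(2), the $H_{n_r}$-module $K_r$ is a direct sum of modules $X_\mu$ with $\mu$ supported on the first $r$ rows. So $x_1^{\ell_r}$ kills $K_r$. Thus $\xi$ satisfies the relations of Lemma \ref{pres}, and the claim follows from Proposition \ref{dc}(3).

\emph{Step 3.} A nonzero vector of $Y_\lambda$ gives a surjection $\psi:P_\lambda\to\widehat Y$. It satisfies $\psi(f\eta)=f(\gamma)\psi(\eta)$ for every block-symmetric polynomial $f$. By Step 2, $\psi(\xi)$ is a nonzero vector of the top weight space of $\widehat Y$. The center of $U(\ggg_r)$ acts on that space by a character with invariant $\wt_r(A)$.

The terms of $\Omega$ involving a box outside the first $r$ rows vanish on $K_r$. So the $x_k$ act on $K_r$ as the corresponding operators for $\ggg_r$. Since $M$ is simple, $M^{(r)}$ is generated by $m_+$ over the centralizer of $h_r$. Hence all its $\ggg_r$-composition factors have invariant $\wt_r(A^0)$.

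Let $v'$ be the product of the last $d-n_r$ factors of $v_\lambda$, and put $\Xi=P_\lambda\cap(K_r\otimes v')$. This space contains $\xi$. It is stable under $\ggg_r$ and under the symmetric polynomials in $x_1,\dots,x_{n_r}$. The map $\psi$ vanishes on all generalized eigenspaces of these polynomials in $\Xi$, except for the one belonging to $\gamma_1+\dots+\gamma_r$. By (C),
$$\wt_r(A)=\wt_r(A^0)+\sum_{s\leqslant r}\sum_i\gamma_s(i)\big([i+1]-[i]\big).$$
Subtracting the identities for $r$ and $r-1$ gives $A_r=A(\gamma)_r$.

\emph{Step 4.} We prove (3). The dual of $U_0(\ggg)$ is spanned by the monomials of degree at most $pN^2$ in the matrix coefficients of $V$. So every simple restricted module occurs in some $V^{\otimes d}$ with $d\leqslant pN^2$. A given module $L=L(A)$ is a quotient of $M\otimes(M^*\otimes L)$, and $M^*\otimes L$ is restricted. Hence $L$ occurs in such an $M_d$, which therefore has a simple $\widehat S$-subquotient $L\otimes Z$.

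The derived group $G'$ of the reductive part of $G_e$ is a product of special linear groups. It lifts to $\widetilde G$, and $Z$ is simple over $G'$. The differential of the action of $T$ on $M_d$ differs from the action of $\mathrm{Lie}\,T\subset\ggg$ by the character $c$. So all weights of $Z$ are congruent modulo $p$. By Steinberg's tensor product theorem, $Z|_{G'}$ is a Frobenius twist $Z_1^{(1)}$.

Each coordinate of the weights of $M_d$ ranges over an interval of length at most $2pN^2$. So the highest weight of $Z_1$ pairs with each coroot to at most $2N^2$. Therefore $Z_1^*$ is a composition factor of $V^{\otimes k}$ over $G'$, for some $k\leqslant2N^3$.

The Frobenius twists $V_{\bar0}^{(1)}$ and $V_{\bar1}^{(1)}$, with the trivial action of $\ggg$, are subquotients of $V^{\otimes p}$ for $\ggg$ and $G_e$. Indeed, they are spanned by $p$-th powers in the symmetric and the exterior superalgebra of $V$, respectively. The tensor product of $Z$ with a suitable product of $k$ of them has a composition factor $Z'$ on which $G'$ acts trivially, and then $\dim Z'=1$. So $L\otimes Z'$ is a subquotient of $M_{d+pk}$, and $d+pk\leqslant3pN^3$.
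\end{proof}

\section{Convolution algebras and the Schur superalgebra}\label{s3}

In this section we identify $S$ with a quotient of the extension algebra of the complexes $\cL_\gamma$. Both algebras will be described as algebras of operators on polynomials. The coefficient field $F$ has characteristic different from $2$.

\subsection{Operators with divisibility conditions}\label{3.1}
Let $\sfP$ be a polynomial ring over $F$, and let $W$ be a product of symmetric groups permuting some of its variables. Let $\mathsf D$ be the product of the positive roots of $W$. Fix a $W$-stable set of pairwise coprime polynomials of degree one, all coprime to $\mathsf D$, and call them \emph{forms}. A \emph{type} $\bw$ consists of a standard parabolic subgroup $W_\bw$ and a $W_\bw$-stable multiset $\Phi_\bw$ of forms. Write $\eu\Phi$ for the product of a multiset $\Phi$.

Every $\sfP^W$-linear map $\sfP^{W_\bw}\to\sfP^{W_{\bw'}}$ can be written uniquely as $a=\sum_{\sigma\in W/W_\bw}a_\sigma\sigma$, with $a_\sigma\in\mathsf D^{-1}\sfP$. Let $\sfC(\bw,\bw')$ be the space of those maps for which
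$$\eu(\Phi_{\bw'}\setminus\sigma\Phi_\bw)\ \text{ divides }\ \mathsf Da_\sigma\quad\text{for all }\sigma .$$
These spaces are closed under composition, so they form a category.

\begin{lemma}\label{formal}
\begin{itemize}
\item[(1)] Complete $\sfC$ over $\sfP^W$ at the orbit of an $F$-point. Then $\bw$ splits into summands, indexed by the $W_\bw$-orbits of points $\bi$ in this orbit. After moving each $\bi$ to the origin, the result is the completion of the category for the stabilizer $W_\bi$, in which the summand $\bi$ has group $W_\bw\cap W_\bi$ and has as its forms the elements of $\Phi_\bw$ vanishing at $\bi$.
\item[(2)] Let $\Phi^0$ be a $W$-stable set of forms, each occurring at most once in every type. Replacing each $\Phi_\bw\cap\Phi^0$ by its complement in $\Phi^0$ gives an isomorphic category.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The completion of $\sfP^{W_\bw}$ splits in the stated way. The space $\sfC(\bw,\bw')$ is the kernel of a map of finitely generated $\sfP^W$-modules, so its formation commutes with completion. Forms which do not vanish at $\bi$ become units and impose no condition.

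(2) Send $a$ to $\eu(\Phi_{\bw'}\cap\Phi^0)^{-1}\circ a\circ\eu(\Phi_\bw\cap\Phi^0)$. This exchanges the two divisibility conditions. The new operator preserves polynomials, because the denominators of its values divide both $\mathsf D$ and a product of forms.
\end{proof}

Let $G$ be a product of complex general linear groups with Weyl group $W$, and identify $\sfP$ with the equivariant cohomology of a point for its maximal torus. Let $B_\bw$ be the parabolic subgroup attached to $W_\bw$. Write $\eta_\sigma$ for the Euler class of the tangent space at $\sigma$ to the $B_{\bw'}$-orbit in $G/B_\bw$. The homology of $G/B_{\bw'}\times G/B_\bw$ is the space of all $\sfP^W$-linear maps $\sfP^{W_\bw}\to\sfP^{W_{\bw'}}$, and it is filtered by $G$-orbits. Consequently, let $a\in\sfC(\bw,\bw')$, and let $\sigma$ represent a double coset which is maximal among those with $a_\sigma\neq0$. Then
\begin{equation}\label{lead}
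a_\sigma=g\cdot\eu(\Phi_{\bw'}\setminus\sigma\Phi_\bw)/\eta_\sigma,\qquad g\in\sfP^{W_{\bw'}\cap\,\sigma W_\bw\sigma^{-1}};
\end{equation}
here we used that forms are coprime to roots. By induction on the Bruhat order, a subspace of $\sfC(\bw,\bw')$ which realizes all the leading terms \eqref{lead} is the whole space.

Suppose now that $\Phi_\bw$ is the multiset of weights of a $B_\bw$-stable subspace $\bE_\bw$ of a representation $\bE$, and that $\bE_{\bw'}\cap\sigma\bE_\bw$ has weights $\Phi_{\bw'}\cap\sigma\Phi_\bw$. Let $\cL_\bw$ be the direct image of the constant sheaf under $G\times^{B_\bw}\bE_\bw\to\bE$. Let $\cZ$ be the fibre product of the two maps for $\bw$ and $\bw'$. As usual, $\Ext^\bullet_G(\cL_\bw,\cL_{\bw'})$ is the homology of $\cZ$ (see \cite[\S8.6]{CG} and \cite[\S2]{Mk1}).

\begin{lemma}\label{geom}
The integral homology of $\cZ$ is free, is spanned by algebraic cycles, and commutes with change of coefficients. The action on equivariant cohomology gives an isomorphism $\Ext_G^\bullet(\cL_\bw,\cL_{\bw'})\cong\sfC(\bw,\bw')$.
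\end{lemma}

\begin{proof}
Over the $G$-orbit of $\sigma$ in $G/B_{\bw'}\times G/B_\bw$, the variety $\cZ$ is a vector bundle with fibre $\bE_{\bw'}\cap\sigma\bE_\bw$. The homology of this stratum is a free module of rank one over the invariants of $W_{\bw'}\cap\sigma W_\bw\sigma^{-1}$, and these invariants are generated by Chern classes. The long exact sequences of the stratification are therefore short exact, which gives the first assertion.

After inverting $\mathsf D$, the localization theorem writes any class as a sum of classes supported on the fibres $\bE_{\bw'}\cap\sigma\bE_\bw$ over the torus fixed points. Pushing forward to $\bE_{\bw'}$ multiplies such a class by $\eu(\Phi_{\bw'}\setminus\sigma\Phi_\bw)$. So the class acts by an element of $\sfC(\bw,\bw')$. A class supported on the closure of the stratum $\sigma$, and restricting to $g$ on that stratum, has leading term \eqref{lead}. Hence the map is bijective.
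\end{proof}

\subsection{The Schur superalgebra}\label{3.2}
Take $\sfP=F[x_1,\dots,x_d]$ and $W=\mathfrak S_d$. The forms are $x_b$ and $\beta_{bc}=x_b-x_c+1$ for $b\neq c$. Divide $\{1,\dots,d\}$ into consecutive blocks, and give each block a sign and a length in $\{0,\dots,l\}$, with the lengths weakly increasing. Write $\ell(b)$ for the length of the block containing $b$. These data define a type $\bw$, in which $W_\bw$ is the Young subgroup and $\Phi_\bw$ consists of
\begin{itemize}
\item the $\beta_{bc}$ such that $b$ is in an earlier block than $c$, or $b$ and $c$ are in the same block of sign $+1$;
\item each $x_b$, with multiplicity $l-\ell(b)$.
\end{itemize}
Let $\widetilde X_\bw=Hv_\bw$ be the $H$-module induced from the character of $W_\bw$ given by the signs. Put $x^\ell=\prod_bx_b^{\ell(b)}$ and $\widetilde X'_\bw=Hx^\ell v_\bw$.

\begin{lemma}\label{hecke}
The space $\sfC(\bw,\bw')$ is identified, contravariantly, with the space of $H$-homomorphisms $\widetilde X_{\bw'}\to\widetilde X_\bw$ which send $\widetilde X'_{\bw'}$ into $\widetilde X'_\bw$. Multiplication by $f\in\sfP^{W_\bw}$ corresponds to $v_\bw\mapsto fv_\bw$.
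\end{lemma}

\begin{proof}
Write $\sigma_k$ for the operator permuting $x_k$ and $x_{k+1}$. The algebra $H$ acts on $\sfP$ by
$$s_k=(x_k-x_{k+1})^{-1}(\beta_{k,k+1}\sigma_k-1).$$
Let $\bo_j$ be the type whose blocks have size one and length $j$. Then $H\subset\sfC(\bo_j,\bo_j)$. Let $\iota_\bw$ be the product of the $\beta_{bc}$ over all $b<c$ in a common block of sign $-1$. The formula for $s_k$ shows that the polynomials on which $W_\bw\subset H$ acts by the given signs are exactly those in $\iota_\bw\sfP^{W_\bw}$.

Let $w\in H$ run over the shortest representatives of $W/W_\bw$. The operators $w\iota_\bw\in\sfC(\bw,\bo_l)$ and $wx^\ell\iota_\bw\in\sfC(\bw,\bo_0)$ have leading terms \eqref{lead} with $g=\pm1$. They are therefore $\sfP$-bases, and
$$\sfC(\bw,\bo_l)=H\iota_\bw\cong\widetilde X_\bw,\qquad\sfC(\bw,\bo_0)\cong\widetilde X'_\bw .$$
So right composition with an element of $\sfC(\bw,\bw')$ is a homomorphism of the required kind, and determines that element.

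Conversely, such a homomorphism sends $\iota_{\bw'}$ to $\iota_{\bw'}a$, for a $\sfP^W$-linear map $a:\sfP^{W_\bw}\to\sfP^{W_{\bw'}}$. Let $\beta_{bc}\in\Phi_{\bw'}\setminus\sigma\Phi_\bw$. If $b<c$, then $\beta_{bc}$ divides $\mathsf D\iota_{\bw'}a_\sigma$ but not $\iota_{\bw'}$, so it divides $\mathsf Da_\sigma$. If $b>c$, then $u=(b\,c)$ lies in $W_{\bw'}$, and the identity $a_{u\sigma}=u(a_\sigma)$ reduces us to the first case. Finally, the condition on $\widetilde X'$ says exactly that the required powers of the $x_b$ divide $\mathsf Da_\sigma$.
\end{proof}

A composition $\lambda=(\lambda_r)_{-1\leqslant r\leqslant a}$ of $d$ defines a type, whose $r$-th block has size $\lambda_r$, sign $\epsilon_r$ and length $\ell_r$. Call $\lambda$ proper if $\lambda_{-1}=\lambda_0=0$. Put $\sfC_d=\bigoplus_{\lambda,\mu}\sfC(\lambda,\mu)$, and let $\mathsf J$ be the ideal generated by the idempotents of the improper $\lambda$. Put $\widetilde X=\bigoplus_\lambda\widetilde X_\lambda$ and $\widetilde X'=\bigoplus_\lambda\widetilde X'_\lambda$. There is a natural surjection $\widetilde X\to X$, which vanishes on the improper summands.

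\begin{prop}\label{schur}
The action of $\sfC_d$ on $\widetilde X$ descends to $X$, and gives an anti-isomorphism $\sfC_d/\mathsf J\to S$. Moreover, $\dim S=\dim\Gamma^d\cB$ over every $F$.
\end{prop}

\begin{proof}
(1) Let $X^\square$ be the module \eqref{xk} obtained by giving length $l$ to all rows, including the auxiliary ones. It contains $X$. By Lemma \ref{pres}, $X^\square=\widetilde X/I\widetilde X$ with $I=Hx_1^lH$. If the entries of a basis tensor $v$ before the $k$-th lie in columns $<j_k$, and those after it lie in columns $\geqslant j_k$, then \eqref{xk} gives $x_kv=e^{(k)}v$. Starting from the generator $v_\lambda^\square$, we move entries to the left, one column at a time and in increasing order of $k$. This shows that
$$v_\lambda=\prod_bx_b^{l-\ell(b)}\,v_\lambda^\square .$$
The map $v_\lambda\mapsto x^\ell v_\lambda$ is an isomorphism $\widetilde X\to\widetilde X'$, so $X^\square\cong\widetilde X'/I\widetilde X'$. Let $\zeta=(x_1\cdots x_d)^l$, which is central in $H$. The last display shows that the kernel of $\widetilde X\to X$ is $\{\xi\mid\zeta\xi\in I\widetilde X'\}$. By Lemma \ref{hecke} it is stable under $\sfC_d$.

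(2) Filter $\widetilde X$ by polynomial degree. Then $\gr\widetilde X=\widetilde V^{\otimes d}$, where $\widetilde V=\bigoplus_rF[x]u_r$ and $u_r$ has the parity of row $r$. Also $\gr\widetilde X'=(\bigoplus_rx^{\ell_r}F[x]u_r)^{\otimes d}$. Let $\cA\subset\End_{F[x]}\widetilde V$ be the span of the $x^ke_{rs}$ with $k\geqslant\max(0,\ell_r-\ell_s)$. For the induced filtration, $\gr\sfC_d^{\rm op}\subset\Gamma^d\cA$. We claim that equality holds.

A spanning set of $\Gamma^d\cA$ is described by numbers $k_{rs}$, which count the tensor factors moved from row $s$ to row $r$, and by polynomials $g_{rs}$ in $k_{rs}$ variables. Here $g_{rs}$ is symmetric if $\epsilon_r=\epsilon_s$, is skew-symmetric otherwise, and is divisible by the $\max(0,\ell_r-\ell_s)$-th power of each variable. Consider the following homomorphisms between the modules $\widetilde X_\bw$. We write $v$ for the generators of both source and target.
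\begin{itemize}
\item[(a)] Splitting a block, by $v\mapsto\sum\pm wv$ over coset representatives; merging adjacent blocks of equal sign and length, by $v\mapsto v$; and interchanging adjacent blocks of equal length, by $v\mapsto wv$.
\item[(b)] Multiplying $v$ by a symmetric polynomial in one block; and changing the sign of one block from $-\epsilon$ to $\epsilon$, by $v\mapsto\prod_{b<c}(x_b-x_c+\epsilon)v$.
\item[(c)] Changing the length of one block by one, so that the lengths remain weakly increasing. We use $v\mapsto v$ if the length decreases, and multiply by the variables of the block if it increases.
\end{itemize}
Each of these preserves the submodules $\widetilde X'$, because $x^\ell$ commutes with the permutations involved. Split the rows into blocks of sizes $k_{rs}$ and apply (b). Use interchanges and (c) to change the length of each block monotonically from $\ell_s$ to $\ell_r$. Then sort the blocks and merge them. The leading term of this composite is the given element of $\Gamma^d\cA$, which proves the claim.

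(3) The map $\cA\to\cB$ is surjective, and its kernel is spanned by the $x^ke_{rs}$ with $k\geqslant\ell_r$. So $\Gamma^d\cA\to\Gamma^d\cB$ is surjective. By \eqref{grS}, $\sfC_d\to S$ is surjective and $\dim S=\dim\Gamma^d\cB$.

The kernel of $\Gamma^d\cA\to\Gamma^d\cB$ is spanned by the orbit sums containing some factor $y=x^ke_{rs}$ with $k\geqslant\ell_r$. Write $y=(x^ke_{ro})e_{os}$, where $o$ is the auxiliary row with the parity of $s$. Suppose that the orbit sum has proper source and target. Then it is the product of two orbit sums. The first one to act has $e_{os}$ in place of every $y$. The second applies $x^ke_{ro}$ to the factors in row $o$ and the identity to all others. So the orbit sum factors through an improper weight. Hence $\gr\mathsf J$ contains this kernel, and $\dim\sfC_d/\mathsf J\leqslant\dim S$. Since $\mathsf J$ acts as zero on $X$, the proof is complete.
\end{proof}

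\subsection{Passage to the cyclic quiver}\label{3.3}
Put $\bS_\nu^F=\bigoplus_{\gamma,\gamma'}\Ext^\bullet_{G_\nu}(\cL^F_\gamma,\cL^F_{\gamma'})$, where $\gamma$ and $\gamma'$ have sum $\nu$. Let $\bJ^F_\nu$ be the ideal generated by the idempotents of the improper $\gamma$.

\begin{corollary}\label{block}
Over $\bbk$ we have $S^{\rm op}\cong\bigoplus_{|\nu|=d}\bS^\bbk_\nu/\bJ^\bbk_\nu$, and the idempotent of $\gamma$ projects each module $Y$ onto $Y_\gamma$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{formal}(1) to $\sfC_d$ at a point $\bi\in\bbf_p^d$. The form $\beta_{bc}$ vanishes at $\bi$ exactly when $i_c=i_b+1$, and then it becomes a weight of $\Hom(U_{i_b+1},U_{i_b})$. The form $x_b$ vanishes exactly when $i_b=0$. The resulting types are those of the subspaces \eqref{flag}. Now use Lemma \ref{geom} and Proposition \ref{schur}. The completion of the graded algebra $\bS^\bbk_\nu/\bJ^\bbk_\nu$ is finite-dimensional, so it is the algebra itself.
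\end{proof}

The next lemma will ensure that no simple module is lost in characteristic zero.

\begin{lemma}\label{flat}
We have $\dim\bS^\bbq_\nu/\bJ^\bbq_\nu=\dim\bS^\bbk_\nu/\bJ^\bbk_\nu$ for all $\nu$.
\end{lemma}

\begin{proof}
Both algebras arise from an integral form whose graded pieces are finitely generated, so the inequality $\leqslant$ holds. It suffices to show that the left-hand sides, summed over $|\nu|=d$, give at least $\dim\Gamma^d\cB$.

Let an extra factor $\bbc^\times$ scale $\Hom(U_0,U_{p-1})$, so that its weights become $x_b-x_c+\hbar$. This gives a graded $\bbq[\hbar]$-algebra whose reduction modulo $\hbar$ is $\bS_\nu^\bbq$. By \eqref{lead}, setting $\hbar=p$ maps it onto the algebra $\sfC'_\nu$ defined as in \S\ref{3.1} by the specialized forms. Let $\mathsf J'_\nu$ be the ideal of $\sfC'_\nu$ generated by the improper idempotents. The graded Nakayama lemma gives
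$$\dim\sfC'_\nu/\mathsf J'_\nu\leqslant\dim\bS^\bbq_\nu/\bJ^\bbq_\nu .$$

Now take $F=\bbq$ in Proposition \ref{schur}. Since $x_1$ is nilpotent on $X$, all eigenvalues of the $x_k$ are integers \cite[Lemma 7.1.2]{Kl}. So $\sfC_d/\mathsf J$ is the direct sum of its completions at multisets of $d$ integers. Write each integer as $i+pk$ with $0\leqslant i<p$, and attach to it a variable of value $pk$ at the vertex $i$. This identifies these multisets with distinct points of the algebras $\sfC'_\nu$. The same forms vanish at corresponding points, so by Lemma \ref{formal}(1) the completions agree. Hence $\sum_\nu\dim\sfC'_\nu/\mathsf J'_\nu\geqslant\dim\sfC_d/\mathsf J=\dim\Gamma^d\cB$.
\end{proof}

\subsection{Passage to KLR algebras}\label{3.4}
Start with the quiver of $\bE_\nu$, which has arrows $i+1\to i$. Replace the arrow $1\to0$ by $1\to *\leftarrow0$, and the arrow $2\to1$ by $1\to{*'}\leftarrow2$. Add vertices $\infty_1,\dots,\infty_l$, each with one arrow to $0$. Call the resulting quiver $\widetilde Q$. Extend $\nu$ to $\tilde\nu$ by $\tilde\nu_*=\nu_0$, $\tilde\nu_{*'}=\nu_2$ and $\tilde\nu_{\infty_j}=1$. To a row of dimension vector $\gamma_r=(k_i)$ attach the word in divided powers
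\begin{align*}
&*^{(k_0)}\,1^{(k_1)}\,{*'}^{(k_2)}\,2^{(k_2)}\,3^{(k_3)}\cdots(p-1)^{(k_{p-1})}\,0^{(k_0)}&&\text{if }\epsilon_r=1,\\
&{*'}^{(k_2)}\,1^{(k_1)}\,{*}^{(k_0)}\,0^{(k_0)}\,(p-1)^{(k_{p-1})}\cdots3^{(k_3)}\,2^{(k_2)}&&\text{if }\epsilon_r=-1.
\end{align*}
Let $\theta_\gamma$ be the concatenation of these words for $r=-1,\dots,a$, with $\infty_j$ inserted after the last row of length $<j$. We also regard $\theta_\gamma$ as a monomial in Lusztig's algebra $\mathbf f$ for $\widetilde Q$.

Let $R$ be the KLR algebra of $(\widetilde Q,\tilde\nu)$. By \cite{VV} and \cite[\S2]{Mk1}, over $\bbz$ and over any field, $R$ is the extension algebra of Lusztig's complexes. The classes of their indecomposable summands form the canonical basis of $\mathbf f$ when $F=\bbq$ (see \cite{Lu1}), and by definition the $p$-canonical basis when $F=\bbk$. Let $1_\gamma\in R$ be the idempotent of $\theta_\gamma$.

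\begin{prop}\label{thin}
There is a surjection $\bigoplus_{\gamma,\gamma'}1_{\gamma'}R1_\gamma\to\bS_\nu$. It is defined on integral forms and preserves the idempotents. Consequently:
\begin{itemize}
\item[(1)] each graded simple $\bS^F_\nu$-module is $\bigoplus_\gamma1_\gamma D$ for a unique simple $R$-module $D$;
\item[(2)] for each indecomposable summand $\cE$, the multiplicities $[\cL^F_\gamma:\cE]$ are the coefficients, at $q=1$, of one canonical (or $p$-canonical) basis element in the monomials $\theta_\gamma$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemmas \ref{formal}(2) and \ref{geom}, we may reverse the arrow $2\to1$. The new arrow $1\to2$ preserves the flag. It is zero on the subquotients of the even rows, and arbitrary on those of the odd rows. For the other arrows the roles of the two parities are opposite. We use this model as the integral form of $\bS_\nu$.

In Lusztig's variety for a word, an arrow maps each step of the flag into the earlier steps. By inspection of the two words above, on the subquotient of a row the arrows $0\to*$ and $2\to{*'}$ are arbitrary. The arrows $1\to*$ and $1\to{*'}$ satisfy the conditions just given for $1\to0$ and $1\to2$, and the remaining arrows satisfy \eqref{flag}.

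Restrict to the open set where $0\to*$ and $2\to{*'}$ are isomorphisms. These isomorphisms identify the flags at their two ends. So, after forgetting the equivariance for the torus at the vertices $\infty_j$, the complex of $\theta_\gamma$ becomes $\cL_\gamma$. On extension groups, restriction to the open set is surjective, because algebraic cycles extend by closure. Forgetting the torus is surjective, because it is so on each stratum in the proof of Lemma \ref{geom}. This gives the surjection. A full functor sends each indecomposable object to an indecomposable object or to zero, and it does not identify distinct surviving ones. This proves (1) and (2).
\end{proof}

\section{Reduction modulo $p$ for KLR algebras of long cycles}\label{s4}

This section is devoted to the proof of Theorem \ref{uniform}. We first show that each simple module is a quotient of a product of boundedly many one-dimensional modules. We then show that such a product is unaffected, in a precise sense, by shortening the cycle. Throughout, ``bounded'' means bounded in terms of $K$ alone.

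\subsection{Recollections}\label{4.1}
Up to isomorphism, the algebra $R_\nu$ does not depend on the orientation, so we orient the cycle cyclically. The generators are denoted by $1_\bi$, $x_k$ and $\psi_k$, and $R_\nu^\Lambda$ is the quotient by the elements $x_1^{\Lambda_{i_1}}1_\bi$. A word $\bi$ \emph{occurs} in a module $D$ if $1_\bi D\neq0$. We use the following facts.
\begin{itemize}
\item[(K1)] For any choice of reduced expressions, the elements $\psi_\sigma x^{\mathbf a}1_\bi$ form a $\bbz$-basis of $R_\nu$. The words occurring in an induction product $D\circ D'$ are the shuffles of words of $D$ and of $D'$ \cite{KL,Ro}.
\item[(K2)] Over any field, graded simple modules are absolutely simple, and their characters are linearly independent \cite[\S3.2]{KL}.
\item[(K3)] Over any field, the rational Grothendieck group of finite-dimensional modules over $\bigoplus_\nu R^\Lambda_\nu$ is the integrable highest weight module $V(\Lambda)$. The operator $e_i$ acts by removing a last letter $i$ \cite{KK}. In particular, $R_\nu^\Lambda\neq0$ implies $(\nu,\nu)\leqslant2(\Lambda,\nu)$ \cite[Proposition 11.4]{Kac}.
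\item[(K4)] A graded simple $R_\nu$-module is an $R_\nu^\Lambda$-module if and only if, for each $i$, none of its words begins with $\Lambda_i+1$ letters $i$ \cite[\S2]{LV}.
\end{itemize}

A \emph{run} is a single letter, or a word $(i,i+1,\dots,j)$ or $(i,i-1,\dots,j)$ of distinct vertices of the cycle. A run $\br$ carries a one-dimensional module $L(\br)$, on which all $x_k$ and $\psi_k$ act as zero. A simple module in which only the word $\br$ occurs is isomorphic to $L(\br)$.

\subsection{Simple modules and runs}

\begin{prop}\label{runs}
Under the hypotheses of Theorem \ref{uniform}, and over any field, every simple $R^\Lambda_\nu$-module $D$ is a quotient of $L(\br_1)\circ\dots\circ L(\br_k)$ for some runs $\br_1,\dots,\br_k$, with $k$ bounded. In particular, the word $\br_1\cdots\br_k$ occurs in $D$.
\end{prop}

\begin{proof}
(1) Call a vertex $i$ \emph{idle} for $D$ if $e_i[D]=0$ and $(\Lambda-\nu,\alpha_i)=0$. Then also $f_i[D]=0$. We claim that the number of vertices which are not idle is bounded.

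Put $q(\nu)=\sum_i(\nu_i-\nu_{i+1})^2$, the sum being over the cycle. By (K3), $q(\nu')\leqslant2K^2+2K^3$ whenever $\nu'\leqslant\nu$ and $R^\Lambda_{\nu'}\neq0$. So $(\Lambda-\nu,\alpha_i)\neq0$ for only boundedly many $i$.

If $e_i[D]\neq0$, then $D$ is a quotient of some $D'\circ L(i)$, where $D'$ is a simple $R^\Lambda_{\nu-\alpha_i}$-module. By (K1), $e_j[D']\neq0$ for every $j\neq i$ with $e_j[D]\neq0$. Hence, if $e_i[D]\neq0$ for $t$ pairwise non-adjacent vertices $i$ of the cycle, then $R^\Lambda_{\nu'}\neq0$ for $\nu'=\nu-\sum\alpha_i$. This gives $\sqrt{2t}\leqslant\sqrt{q(\nu)}+\sqrt{q(\nu')}$, and proves the claim.

(2) Choose a set $J$ of bounded size which contains all vertices that are not idle, all pendant vertices and their neighbours, and some vertex of the cycle. Enlarge it so that each of its vertices on the cycle has a neighbour in $J$ on the cycle. The complement of $J$ is a union of at most $|J|$ intervals, which we call gaps. If $\nu\neq0$, choose $i$ with $e_i[D]\neq0$. Then $i\in J$, and $i$ is adjacent to at most one end of one gap.

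Suppose that $i$ is not adjacent to a gap. Let $D'\boxtimes L(i)$ be a simple submodule of the restriction of $D$. Then $D$ is a quotient of $D'\circ L(i)$, and all vertices in the gaps are idle for $D'$.

Suppose that $i$ is adjacent to a gap. Number this gap $1,\dots,t$, starting next to $i$. The vector $[D]$ is invariant under the corresponding $\mathfrak{sl}_{t+1}$. So $e_i[D]$ is a lowest weight vector of a $(t+1)$-dimensional representation of it. Hence, for letters $j_1,\dots,j_s$ in the gap, $e_{j_s}\cdots e_{j_1}e_i[D]\neq0$ exactly when $(j_1,\dots,j_s)=(1,\dots,s)$. Put $\beta=\alpha_i+\alpha_1+\dots+\alpha_t$. The restriction of $D$ to $R_{\nu-\beta}\otimes R_\beta$ is nonzero, and the only word of weight $\beta$ in it is the run $\br=(t,\dots,1,i)$. Choose a simple submodule $D'\boxtimes L(\br)$. Then $D$ is a quotient of $D'\circ L(\br)$. The vertices $1,\dots,t-1$ and all vertices of the other gaps are idle for $D'$. We add $t$ to $J$.

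In both cases we repeat the procedure with $D'$. Since $\nu_j\leqslant K$, each gap is traversed at most $K$ times, and each traversal adds one vertex to $J$. So $J$ remains bounded. Each step removes a letter belonging to $J$, so the number of steps is bounded.
\end{proof}

\subsection{Shortening the cycle}
Fix runs $\br_1,\dots,\br_k$, and put $\Delta=L(\br_1)\circ\dots\circ L(\br_k)$, formed over $\bbz$. Let $\bj$ and $\bj'$ be words of the same weight as $\bi=\br_1\cdots\br_k$, each a concatenation of at most $k$ runs. Let $\mathbf 1$ be the sum of the distinct idempotents among $1_\bj$ and $1_{\bj'}$.

\begin{prop}\label{finite}
For fixed $k$ and $K$, the pairs consisting of the lattice $\mathbf1\Delta$ and the image of $\mathbf1R_\nu\mathbf1$ in $\End_\bbz(\mathbf1\Delta)$ fall into finitely many isomorphism classes, as the length of the cycle and all the other data vary.
\end{prop}

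The proof uses a combinatorial lemma. Let $I$ be an interval of vertices. Let $I^-$ be obtained from $I$ by removing $k^2$ vertices at each end.

\begin{lemma}\label{comb}
Suppose that we are given $h\leqslant k$ colours, each of which is increasing or decreasing, and $h$ linearly ordered slots. Each slot has a direction, increasing or decreasing, at each edge of $I$. Assume that, for all slots with at most one exception, this direction is the same at every edge. For $i\in I$ let $\pi_i$ be a bijection from colours to slots. Suppose that, for each colour $b$ and each edge $\{i,i+1\}$ of $I$,
$$\pi_i(b)\leqslant\pi_{i+1}(b)\ \text{ if $b$ is increasing},\qquad\pi_i(b)\geqslant\pi_{i+1}(b)\ \text{ if $b$ is decreasing},$$
with equality only if this slot has the direction of $b$ at that edge. Then $\pi_i$ is constant on $I^-$, and at the edges of $I^-$ each slot has the direction of its colour.
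\end{lemma}

\begin{proof}
Each sequence $\pi_i(b)$ is monotone, so $\pi_i=\pi_{i+1}$ for all but fewer than $k^2$ edges. Call these edges stationary. At a stationary edge, the increasing colours occupy exactly the increasing slots. Their number determines the direction of the exceptional slot, so the set of increasing slots is the same at all stationary edges. Hence the sum of the $\pi_i(b)$ over the increasing colours has the same value at any two stationary edges. By monotonicity, each term is constant between them. The same holds for the decreasing colours. Every edge of $I^-$ lies between two stationary edges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
There are only finitely many data for each length of the cycle. If the cycle is long enough, it contains an interval $I_0$ of $6k^2+6$ vertices which contains no neighbour of a pendant vertex, and no end of any of the runs of $\bi$, $\bj$, $\bj'$. Each of these runs traverses $I_0$ or misses it. Put $I_1=I_0^-$, $I_2=I_1^-$ and $I_3=I_2^-$. We show that deleting the two middle vertices of $I_3$ does not change the pair. The proposition then follows by induction on the length.

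\emph{Step 1: a seminormal basis.} Deform $L(\br_b)$ over $\bbz[z_b]$ by letting all $x_j$ act as $z_b$. Let $\Delta_z$ be the induction product of the deformed modules, and let $v$ be its generator. Then $\Delta=\Delta_z/(z_1,\dots,z_k)$. A \emph{state} is a shuffle of $\br_1,\dots,\br_k$, in which the letters of $\br_b$ have colour $b$. Applying the intertwiners of \cite[\S1]{KKK} to $v$ and rescaling, we obtain a basis $\{m_\tau\}$ of $\Delta_z\otimes\bbq(z)$ indexed by the states, with $m_\bi=v$. In this basis, $x_j$ acts by the variable of the colour in position $j$. If positions $j,j+1$ of $\tau$ carry letters $i,i'$ with colours $b,b'$, then
\begin{equation}\label{semi}
\psi_jm_\tau=\begin{cases}0&\text{if }b=b',\\
(z_b-z_{b'})^{-1}(m_{s_j\tau}-m_\tau)&\text{if }b\neq b',\ i=i',\\
(z_b-z_{b'})\,m_{s_j\tau}&\text{if }b\neq b',\ i\to i',\\
m_{s_j\tau}&\text{otherwise.}\end{cases}
\end{equation}

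\emph{Step 2: generators.} Call a word \emph{blocked} if its letters from $I_2$ occur in consecutive monotone traversals of $I_2$. A \emph{strand} of a blocked word is such a traversal, or a single letter outside $I_2$. Consider the sum of the weight spaces of $\Delta_z$ for the blocked words. Let $R^\flat$ be the $\bbz[z]$-algebra of operators on it generated by the idempotents, the $x_j$, and the crossings of two adjacent strands.

Let $\mathbf b,\mathbf b'\in\{\bi,\bj,\bj'\}$. We claim that $1_{\mathbf b'}R_\nu1_{\mathbf b}$ acts on $\Delta_z$ through $R^\flat$. We may assume that $1_{\mathbf b}\Delta_z\neq0$. Let $\sigma$ be a permutation taking $\mathbf b$ to $\mathbf b'$. If $\sigma$ is induced by a permutation of the strands, choose a reduced expression made of crossings of strands. Then $\psi_\sigma x^{\mathbf a}1_{\mathbf b}$ acts through $R^\flat$.

Otherwise write $\sigma=wu_1u_2\cdots$, where $u_t$ permutes the $t$-th run of $\mathbf b$ and $w$ is a shuffle of the runs. Choose the reduced expression accordingly, so that the factors $\psi_{u_t}$ commute. Suppose that no $u_t$ reverses the order of two adjacent vertices of $I_1$. Apply Lemma \ref{comb} to $I_1$, with the runs of $\mathbf b$ through $I_0$ as colours and those of $\mathbf b'$ as slots. It shows that $\sigma$ is induced by a permutation of the strands, contrary to assumption.

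So some $u_t$ reverses an edge of $I_1$. Then the word $u_t\mathbf b$ has no state. Indeed, apply Lemma \ref{comb} on $I_0$ to a state of $\mathbf b$ and to a supposed state of $u_t\mathbf b$, with the runs $\br_b$ through $I_0$ as colours. The number of increasing slots at that edge would be the same in both words, whereas it differs by one. Thus $\psi_\sigma x^{\mathbf a}1_{\mathbf b}$ acts as zero. By (K1), the claim follows.

In particular, $\mathbf1\Delta_z=\mathbf1R^\flat v$, and the image of $\mathbf1R_\nu\mathbf1\otimes\bbz[z]$ is $\mathbf1R^\flat\mathbf1$. So our pair is determined by the matrices of the generators of $R^\flat$ in the basis $\{m_\tau\}$.

\emph{Step 3: comparison.} Apply Lemma \ref{comb} to $I_2$. In every state of a blocked word, each traversal has constant colour on $I_3$. The same holds for the shortened cycle. So deleting the two vertices gives bijections between the blocked words, and between their states. We check that the generators have the same matrices.

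An $x_j$ at a deleted letter acts like the one at its neighbours in the traversal. A crossing of two single letters is unaffected. So is the crossing of a traversal with a single letter, since that letter is not adjacent to the deleted vertices.

Finally consider the crossing of two traversals, with colours $b$ and $b'$ on $I_3$. It contains exactly one crossing of equal letters for each vertex of $I_2$. The final state determines whether the colours are exchanged at that crossing, and this choice is constant on $I_3$. So by \eqref{semi} each matrix entry is a single product, with a factor for each vertex and a factor for each edge. Here we count a crossing of adjacent vertices of the same colour as a factor $0$; any path that leaves the set of states does so first at such a crossing.

Each vertex of $I_3$ contributes the same factor $\pm(z_b-z_{b'})^{-1}$. Each edge of $I_3$ accounts for two crossings, exactly one of which follows the arrow. So all edges of $I_3$ contribute the same factor, which is $0$ or $\pm(z_b-z_{b'})$. If it is $0$, the entry vanishes for both cycles. If not, the two deleted vertices and the two deleted edges together contribute $1$. This completes the proof.
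\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
Let $k$ be the bound in Proposition \ref{runs}. Take one of the finitely many pairs in Proposition \ref{finite}, for products of at most $k$ runs, and an absolutely simple composition factor of the lattice over $\bbq$. Choose a stable lattice in this factor. By Burnside's theorem, the ring maps onto a subring of finite index in the endomorphism ring of that lattice. So the factor remains absolutely simple modulo every prime not dividing the index. Let $p_1(K)$ exceed all these finitely many indices.

Let $D$ be a simple $R_\nu^\Lambda$-module over $\bbq$. It is a quotient of $\Delta\otimes\bbq$ for some product $\Delta$ of at most $k$ runs. Let $\overline D$ be a reduction of $D$ to $\overline\bbf_p$, with $p\geqslant p_1(K)$, and suppose that it has two composition factors. By Proposition \ref{runs}, they contain words $\bj$ and $\bj'$ made of at most $k$ runs. Then $\mathbf1\overline D$ is a reducible $\mathbf1R_\nu\mathbf1$-module. But it is a reduction of $\mathbf1D$, which is an absolutely simple composition factor of $\mathbf1\Delta\otimes\bbq$. By the Brauer--Nesbitt theorem, this contradicts the choice of $p_1(K)$. \qed

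\section{The character formulas}\label{s5}

We now combine the results of the preceding sections.

\subsection{Proof of Theorem \ref{allp}}\label{5.1}
Let $F=\bbk$ or $\bbq$. Up to shift, the indecomposable summands $\cE$ of the complexes $\cL^F_\gamma$ correspond to the graded simple $\bS^F_\nu$-modules $Y$, and
\begin{equation}\label{mult}
\dim Y_{\gamma'}=[\cL^F_{\gamma'}:\cE]\qquad\text{for all }\gamma'.
\end{equation}
(For $F=\bbq$, these modules are absolutely simple by Proposition \ref{thin} and (K2).) If $\gamma$ is proper and $\gamma'$ is improper, then $\lambda(\gamma')>\lambda(\gamma)$. So $\gamma$ is $F$-admissible exactly when some simple $\bS_\nu^F/\bJ^F_\nu$-module $Y$ has $Y_\gamma\neq0$ and has largest weight $\lambda(\gamma)$. The quotient algebra is finite-dimensional, so all its simple modules are gradable.

Take $F=\bbk$. By Corollary \ref{block} and Proposition \ref{simple}(1), the $\bbk$-admissible $\gamma$ correspond bijectively to the simple $S$-modules, and $\cE^\bbk_\gamma$ is unique. By \eqref{mult} and Proposition \ref{simple}(2),
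$$\ch M\cdot\sum_{\gamma'}[\cL^\bbk_{\gamma'}:\cE^\bbk_\gamma]\,t^{\lambda(\gamma')}=\ch L(A(\gamma))\cdot\ch Z .$$
By Proposition \ref{simple}(3), each $\Gamma^\bbk(A)$ contains an element with $\dim Z=1$. These elements are exactly the ones that attain the minimum, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{main}}
Put $K=12N^3+5N$, and assume that $p$ is odd and $p\geqslant p_1(K)$. Let $|\nu|\leqslant3pN^3$, and suppose that $\bS_\nu/\bJ_\nu\neq0$. By Lemma \ref{flat}, this condition is the same over $\bbq$ and over $\bbk$.

\emph{Step 1: $\nu$ has bounded entries.} There is a $\bbk$-admissible $\gamma$ with sum $\nu$, and $A(\gamma)$ is a tableau. Hence
$$\sum_i|\gamma_r(i)-\gamma_r(i+1)|\leqslant2\ell_r .$$
So the entries of $\gamma_r$ differ from one another by at most $\ell_r$. It follows that $\nu_i\leqslant3N^3+N$ for all $i$.

\emph{Step 2: the level is bounded.} Let $Y$ be a simple $\bS^\bbq_\nu/\bJ^\bbq_\nu$-module, and let $D$ be the simple $R$-module given by Proposition \ref{thin}. Let $i$ be a vertex of the cycle of $\widetilde Q$ other than $0$, $2$, $*$ and $*'$. We claim that no word of $D$ begins with $i$.

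Suppose otherwise. Then the restriction of $D$ has a simple submodule $L(i)\boxtimes D'$, and $D$ is a quotient of $L(i)\circ D'$. Some word $\theta_\gamma$ with $\gamma$ proper occurs in $D$, where we expand the divided powers. By (K1), deleting one letter $i$ from it gives a word of $D'$. Putting this letter back at the front gives a word of $D$. That word is $\theta_{\gamma'}$, where $\gamma'$ is obtained from $\gamma$ by moving one unit at the vertex $i$ to the row $-1$. So $Y_{\gamma'}\neq0$ with $\gamma'$ improper, a contradiction.

By (K4), $D$ is an $R^\Lambda_{\tilde\nu}$-module, where $\Lambda_i=\tilde\nu_i$ at $0$, $2$, $*$, $*'$ and the $\infty_j$, and $\Lambda_i=0$ elsewhere. By Step 1, $\sum_i\Lambda_i\leqslant K$. By Theorem \ref{uniform}, the reduction of $D$ to $\bbk$ is simple. Hence so is the reduction $\overline Y$ of $Y=\bigoplus_\gamma1_\gamma D$.

\emph{Step 3: reduction is bijective.} By Lemma \ref{flat}, the $\bbz_{(p)}$-form of $\bS_\nu/\bJ_\nu$ is free of finite rank. So every simple module over $\bbk$ is a composition factor of some $\overline Y$, and by Step 2 it is equal to $\overline Y$. If $\overline Y_1\cong\overline Y_2$, then the corresponding modules $D_1$ and $D_2$ have isomorphic reductions, and hence the same character. By (K2), $D_1\cong D_2$.

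Thus $Y\mapsto\overline Y$ is a bijection between the simple modules of $\bS_\nu^\bbq/\bJ_\nu^\bbq$ and those of $\bS^\bbk_\nu/\bJ^\bbk_\nu$, and it preserves all the dimensions $\dim Y_{\gamma'}$. By \S\ref{5.1}, $\Gamma^\bbq(A)=\Gamma^\bbk(A)$, the sheaf $\cE^\bbq_\gamma$ is unique, and
$$[\cL^\bbq_{\gamma'}:\cE^\bbq_\gamma]=[\cL^\bbk_{\gamma'}:\cE^\bbk_\gamma]\qquad\text{for all }\gamma'.$$
Theorem \ref{main} now follows from Theorem \ref{allp}. \qed

\begin{rem}
We have not estimated $p_0(N)$. Williamson's counterexamples \cite{Wi} to the expected bounds in Lusztig's conjecture indicate that it must be large, even when $n=0$ and $\chi=0$. Our method uses Schur--Weyl duality in type $A$, and we make no claim about the other basic Lie superalgebras.
\end{rem}

\end{document}
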